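# Global regularity for the one-dimensional Euler–Poisson system with small non-localized data

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every small Sobolev perturbation of the constant equilibrium of the one-dimensional electron Euler–Poisson system gives a global smooth solution. The solution stays uniformly small in the same Sobolev space and disperses. No spatial weight and no neutrality condition is assumed, and every polytropic pressure law is allowed. Global regularity was previously known only for localized data. For unweighted data of size $\varepsilon$, the best known lifespan was of order $\varepsilon^{-4}$.

## 1. Introduction

An electron fluid in a fixed ion background obeys

$$
n_t+(nv)_x=0,\qquad v_t+vv_x+\frac{P(n)_x}{n}=E,\qquad E_x=n-1,\qquad E_t=-nv. \tag{1.1}
$$

The last equation is Ampère's law, which fixes the constant of integration in $E$. Without the electric field, arbitrarily small smooth disturbances form shocks. The basic question is whether the field prevents this for all small smooth disturbances.

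### Previous results

Guo [G] constructed small global irrotational solutions in three dimensions, and Germain, Masmoudi and Pausader [GMP] removed his neutrality assumption. The two-dimensional case is due to Ionescu and Pausader [IP] and to Li and Wu [LW].

In one dimension, Guo, Han and Zhang [GHZ] proved global existence and modified scattering for $P=n^3/3$. Their data are neutral and small both in $H^{300}$ and in a space with weight $x$. Their bound on the top Sobolev norm grows like a small power of $t$. The related global results of Delort [D], Stingo [St], and Cheng, Qu and Xie [CQX] also require spatial localization. Hou, Tao and Yin [HTY] stated the expectation that the weight $\langle x\rangle^{1/2+}$ suffices for (1.1).

Without weights, the best known result is the lifespan $c\varepsilon^{-4}$ for quasilinear Klein–Gordon equations. See Huang, Ifrim and Tataru [HIT], and also Hou and Yin [HY].

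Ifrim and Tataru conjectured that one-dimensional defocusing cubic dispersive flows have global dispersive solutions for all small data. They proved this for phase-invariant semilinear and quasilinear Schrödinger flows [IT1, IT2] and for semilinear flows with general dispersion [IT3]. The higher-dimensional version of the conjecture was recently proved for gravity waves by Ifrim, Pineau and Tataru [IPT].

### Results

We assume that $P$ is smooth near $1$ and that

$$
P'(1)>0,\qquad P'''(1)+6P''(1)+6P'(1)>0. \tag{1.2}
$$

For $P=n^\gamma/\gamma$ the second quantity is $(\gamma+1)(\gamma+2)$, so every $\gamma>0$ is allowed.

**Theorem 1.** *Assume (1.2) and let $N\ge120$ be an integer. There is $\varepsilon_0>0$ with the following property. Suppose that*

$$
\varepsilon:=\|n_0-1\|_{H^{N+1}}+\|\partial_xv_0\|_{H^N}\le\varepsilon_0,
$$

*and let $E_0$ be any primitive of $n_0-1$. Then (1.1) has a unique global classical solution with $(n-1,v_x)\in C(\mathbb R;H^{N+1}\times H^N)$. It satisfies*

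$$
\sup_t\|(n-1,v_x)\|_{H^{N+1}\times H^N}\lesssim\varepsilon,\qquad
\|(n_x,v_{xx})\|_{L^6_{t,x}}\lesssim\varepsilon^{2/3},\qquad
\|(n-1,v_x)\|_{L^8_tL^\infty_x}\lesssim\varepsilon^{3/4},
$$

*and $\|(n-1,v_x)(t)\|_{L^\infty}\to0$ as $|t|\to\infty$. If $E_0,v_0\in L^2$, then also $\|(E,v)(t)\|_{L^\infty}\to0$.*

The total charge may be nonzero or undefined, and the energy may be infinite. The uniform bound on the top norm improves on [GHZ] even for their data. We claim no decay rate, since even the linear flow has no uniform rate for unweighted data. The number $120$ is not optimized.

In Lagrangian coordinates, Theorem 1 reduces to the following statement.

**Theorem 2.** *Let $\sigma(w)=w+\alpha w^2+\beta w^3+O(w^4)$ be smooth near $0$, with $\beta>0$, and let $N\ge120$. If $\varepsilon=\|(w,w_t)(0)\|_{H^{N+1}\times H^N}$ is small enough, the solution of*

$$
w_{tt}+w=\sigma(w)_{xx} \tag{1.3}
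$$

*is global, and*

$$
\sup_t\|(w,w_t)\|_{H^{N+1}\times H^N}\lesssim\varepsilon,\qquad
\|(w_x,w_{tx})\|_{L^6_{t,x}}\lesssim\varepsilon^{2/3},\qquad
\|(w,w_t)\|_{L^8_tL^\infty_x}\lesssim\varepsilon^{3/4}.
$$

To our knowledge, this is the first proof of the one-dimensional Ifrim–Tataru conjecture for a quasilinear Klein–Gordon equation. The equation has quadratic terms and no phase symmetry, and its defocusing coefficient vanishes at frequency zero.

### Method

We follow the strategy of [IT1, IT2]. Local conservation laws are corrected by normal forms and then inserted into interaction Morawetz identities, which go back to [CKSTT, PV]. We also use Shatah's normal form [Sh] and modified energies [AD, HITW, GHZ]. Three further points are needed.

1. We use two families of conservation laws. The first loses no derivatives and controls high–low interactions. The second loses derivatives but reveals the defocusing sign.
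2. The sign is that of the nonlinear frequency shift of a Langmuir wave (compare [DL]). It is positive at every nonzero wave number when $\beta>0$.
3. The degeneracy at frequency zero is matched by a second-order vanishing of the error terms. We choose an unknown that preserves this vanishing and also diagonalizes the principal part.

**Notation.** Put $\omega(\xi)=\langle\xi\rangle=(1+\xi^2)^{1/2}$, $V=\omega'$, $D=-i\partial_x$, $\Lambda=\langle D\rangle$ and $f^y(x)=f(x+y)$. Let $\chi$ be a smooth even cutoff, supported in $[-1,1]$ and equal to $1$ near $0$.

Two absolute constants, $\delta\le1/100$ and $R\ge10$, are fixed in Section 6. Implicit constants may depend on $N,\sigma,\delta,R$. They never depend on the time interval, on translations or on frequency indices.

## 2. Multilinear forms

Write $z^+=z$ and $z^-=\bar z$. The *form* of degree $d$ with signs $\iota_j=\pm$ and smooth symbol $m$ is

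$$
m[z](x)=(2\pi)^{-d}\int e^{ix\Xi}\,m(\xi)\prod_{j=1}^d\widehat{z^{\iota_j}}(\xi_j)\,d\xi,\qquad \Xi=\sum_j\xi_j .
$$

We allow finite sums of forms, and a subscript then denotes the part of a given degree. Set

$$
\theta_j=\iota_j\xi_j,\qquad \Omega=\sum_j\iota_j\langle\xi_j\rangle .
$$

The derivative $\partial_x$ multiplies the symbol by $i\Xi$. The time derivative along $z_t=-i\Lambda z$ multiplies it by $-i\Omega$.

Let $M_1\ge M_2\ge\cdots$ be the numbers $\langle\xi_j\rangle$ in decreasing order, with $M_3=1$ if $d\le2$. We use the following terms.

- For $a,b\ge0$, $m\in S(a,b)$ means $|\partial^\gamma m|\lesssim_\gamma M_1^aM_3^b$ for all $\gamma$.
- A *density* is a form supported in $|\Xi|\lesssim1$. On its support $M_1\approx M_2$.
- A set is *balanced* if $M_1\lesssim M_3$ on it.
- The *diagonal* is the set $\theta_1=\dots=\theta_d$.
- A symbol *vanishes to order $e$* if it is $O(|\xi|^e)$ at the origin.
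- A form is *skew* if it is real-valued for every $z$ and its symbol is purely imaginary.

The following rules are elementary.

**(R1)** We have $S(a,b+1)\subset S(a+1,b)$, and the two bounds agree on balanced sets. If $a'\le a$, the product of densities in $S(a,b)$ and $S(a',0)$ lies in $S(a,a'+b)$. Indeed, each factor has two frequencies comparable to its largest one.

**(R2)** Substituting a form in $S(a',0)$ for one input of a form in $S(a,b)$ gives a form in $S(a+a',b)$. Indeed, merging frequencies increases $M_1$ and $M_3$ by at most a constant factor. Substitution preserves $\Xi$, and orders of vanishing add.

**(R3)** If $m$ vanishes on the zero set of a fixed linear function $\ell$, then $m/\ell$ is smooth. Its derivatives at a point are bounded by those of $m$ in a unit neighbourhood.

**Lemma 2.1.** *Work on the hyperplane $\Xi=0$, with tangential derivatives.*

*(a) If $d=3$, or if $d=4$ and $\sum\iota_j\ne0$, then $|\partial^\gamma\Omega^{-1}|\lesssim|\Omega|^{-1}\lesssim M_1$. If $d=3$, then $|\Omega|^{-1}\lesssim M_3$.*

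*(b) For the signs $(+,-,+,-)$,*

$$
\Omega=(\theta_1-\theta_2)(\theta_1-\theta_4)Q,\qquad Q\gtrsim M_1^{-3},\qquad|\partial^\gamma Q|\le C_\gamma Q,
$$

*with absolute constants $C_\gamma$.*

*Proof.* Positive functions satisfying $|\partial^\gamma f|\lesssim f$ for all $\gamma$ are closed under sums, products, quotients and linear substitutions. Examples are $\omega$, $\omega''=\omega^{-3}$ and $\omega_+(\xi)=\langle\xi\rangle+\xi$.

(a) If all signs agree, then $|\Omega|=\sum\langle\xi_j\rangle$. Otherwise exactly one sign differs, say the last. Multiplying out and using $1/\omega_+(\xi)=\langle\xi\rangle-\xi$ gives

$$
|\Omega|\sum_{j\le d}\langle\xi_j\rangle=d-2+\sum_{i\ne j,\ i,j<d}\frac{\omega_+(\xi_i)}{\omega_+(\xi_j)} .
$$

This proves the first assertion. For $d=3$ and $i=1,2$ we have

$$
\langle\xi_1\rangle+\langle\xi_2\rangle-\langle\xi_1+\xi_2\rangle\ge\langle\xi_i\rangle-|\xi_i|\ge\frac1{2\langle\xi_i\rangle}.
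$$

The left side is also at least $1$ if $|\xi_3|$ is the smallest of the three frequencies.

(b) Take $Q=\int_0^1\!\int_0^1\omega''\big(\theta_1+s(\theta_2-\theta_1)+s'(\theta_4-\theta_1)\big)\,ds\,ds'$. ∎

**Lemma 2.2 (division).** *Let $s$ be a skew density of degree $3$ or $4$. Order its signs in a fixed way, and symmetrize in inputs of equal sign. Let $\pi$ be the orthogonal projection onto $\Xi=0$. Then*

$$
\rho=\chi(\Xi)\,\Big(\frac{s}{i\Omega}\Big)\circ\pi,\qquad j=\frac{i\Omega\rho-s}{i\Xi} \tag{2.1}
$$

*are smooth densities satisfying*

$$
s-i\Omega\rho+i\Xi j=0. \tag{2.2}
$$

*The density $\rho$ is real-valued and has a real symbol. If $s$ vanishes to order $e+2$, then $\rho$ and $j$ vanish to orders $e$ and $e+1$. If $s\in S(a,b)$ is quartic with balanced support and $a\ge1$, then $\rho\in S(a-1,b+4)$ and $j\in S(a,b+4)$.*

*Proof.* On $\Xi=0$, the phase can vanish only for the signs $(+,-,+,-)$. The part of $s$ with these signs is itself real-valued, as one sees by averaging over $z\mapsto e^{i\phi}z$. Hence

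$$
\overline{s(\theta_1,\theta_2,\theta_3,\theta_4)}=s(\theta_2,\theta_1,\theta_4,\theta_3).
$$

Thus $s$ is real, and therefore zero, where $\theta_1=\theta_2$ and $\theta_3=\theta_4$. By symmetry it is also zero where $\theta_1=\theta_4$ and $\theta_2=\theta_3$.

Lemma 2.1 and (R3) now show that $\rho$ is smooth and loses at most a factor $M_1^3$. The numerator of $j$ vanishes on $\Xi=0$, so (R3) applies again. The stated classes follow from (R1).

For the resonant signs, division lowers the order of vanishing by two, while $\Omega=O(|\xi|^2)$. For the other signs it does not lower the order. In both cases $\Omega\rho$ vanishes to order $e+2$, which gives the claim for $j$.

Finally, conjugating a form reverses all signs and frequencies, which changes $i\Omega$ into its complex conjugate. So $\rho$ is real-valued, and its symbol is real by (2.1). ∎

## 3. The unknown and the norms

Until Section 7, $w$ is an $H^\infty$ solution of (1.3) on $[0,T]$ that is small in $H^{N+1}\times H^N$. Space-time norms are taken over $[0,T]\times\mathbb R$. Define

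$$
h=\sqrt{\sigma'(w)}-1,\qquad G=\int_0^w\big(\sqrt{\sigma'(s)}-1\big)\,ds,\qquad \Pi=1-\Lambda^{-2},
$$

$$
q=w+\Pi G,\qquad z=\Lambda q+iw_t .
$$

The operators $\Pi$, $\Lambda^{-1}$ and $\Lambda^{-2}\partial_x$ are convolutions with finite measures. Since $G=O(w^2)$, we get

$$
\|w\|_{L^\infty}\approx\|q\|_{L^\infty}\lesssim\|z\|_{L^\infty},\qquad \|z\|_{H^N}\approx\|(w,w_t)\|_{H^{N+1}\times H^N}.
$$

### Norms

Choose a real $\varphi\in C_c^\infty(-1,1)$ with $\sum_k\varphi(\cdot-k)=1$. Choose $0\le\psi\in C_c^\infty(-4,4)$ with $\psi=1$ on $[-3,3]$. For $k\in\mathbb Z$ put $\varphi_k(\theta)=\varphi(\theta/\delta-k)$ and $\psi_k(\theta)=\psi(\theta/\delta-k)$. With $W(x)=\langle x\rangle^{-2}$, set

$$
z_k=\varphi_k(D)z,\qquad Z_k=\psi_k^2(D)z,\qquad A_k=W*|z_k|,\qquad A_k'=W*|\partial_xz_k|.
$$

Let $L=3R/\delta$, and write $k\sim l$ if $|k|<L\langle l\rangle$ and $|l|<L\langle k\rangle$. Define

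$$
\begin{aligned}
\mathcal E&=\sup_t\|z\|_{H^N},\\
\mathcal S&=\sup_{k,y}\ \langle k\rangle^{N+40}\|Z_k^2\,\partial_xZ_k^y\|_{L^2_{t,x}},\\
\mathcal B_1&=\sup_{k\sim l,\ y}\ \langle k\rangle^{N+6}\|\partial_x(z_k\overline{z_l^y})\|_{L^2_{t,x}},\\
\mathcal B_2^2&=\sup_{l,y}\ \langle l\rangle^{12}\sum_{|k|\ge L\langle l\rangle}\langle k\rangle^{2N}\|A_kA_l^y\|^2_{L^2_{t,x}} .
\end{aligned}
$$

Put $\mathcal B=\mathcal B_1+\mathcal B_2$ and $\mathcal D=\mathcal B+\mathcal S$. All these quantities are finite, and we assume $\mathcal E\le1$. Our goal is to prove $\mathcal D\lesssim\mathcal E^2$ and $\mathcal E\lesssim\varepsilon$.

Frequency localization gives $|z_k|\lesssim A_k$ and $|\partial_xz_k|\lesssim A_k'\lesssim\langle k\rangle A_k$. It also gives $A_k\lesssim A_k'$ when $|k|\ge2$.

Call two indices *far* if they differ by at least $3$. Call a collection of indices *close* if no two of them are far. The following bounds hold with arbitrary translations in each factor:

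$$
\|A_k\|_{L^\infty_{t,x}}\lesssim\langle k\rangle^{-N}\mathcal E, \tag{3.1}
$$

$$
\|A_kA_l\|_{L^2_{t,x}}\lesssim\langle k\rangle^{-N}\langle l\rangle^{-6}\mathcal B\qquad(k,l\text{ far},\ |k|\ge|l|), \tag{3.2}
$$

$$
\|A_{k_1}A_{k_2}A'_{k_3}\|_{L^2_{t,x}}\lesssim\langle k_3\rangle^{-N-40}\mathcal S\qquad(k_1,k_2,k_3\text{ close}). \tag{3.3}
$$

The first is Bernstein's inequality. For (3.2), use $\mathcal B_2$ unless $k\sim l$. If $k\sim l$, the spectrum of $z_k\overline{z_l^y}$ avoids $(-\delta,\delta)$, so $\mathcal B_1$ and Minkowski's inequality apply. For (3.3), write $z_{k_j}=\varphi_{k_j}(D)Z_{k_3}$ and use $|Z^yZ^{y'}|\le|Z^y|^2+|Z^{y'}|^2$.

At each time, $\|z_k\|_{L^\infty}^4\le4\|z_k\|_{L^2}\|z_k^2\partial_xz_k\|_{L^2}$. Also $|\partial_xz_k|^3\lesssim\langle k\rangle^2A_k^2A_k'$. Applying (3.3) and summing in $k$ gives

$$
\|z\|_{L^8_tL^\infty_x}\lesssim(\mathcal E\mathcal S)^{1/4},\qquad\|z_x\|_{L^6_{t,x}}\lesssim\mathcal S^{1/3}. \tag{3.4}
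$$

### The equation

**Lemma 3.1.** *With $g=h\Lambda^{-2}G_x$, we have*

$$
z_t+i\Lambda z=\mathcal T(h,z)+ig_x,\qquad
\mathcal T(h,z)=\Lambda\Pi(h\operatorname{Im}z)+i\partial_x\big(h\,\partial_x\Lambda^{-1}\operatorname{Re}z\big). \tag{3.5}
$$

*Each of $\Lambda h$ and $g_x$ is a finite sum of forms in $z$ with real symbols in $S(0,0)$, plus a remainder of size $O(\mathcal D^2)$ in $L^1_tH^N$. The expansion of $\Lambda h$ starts with $\alpha\operatorname{Re}z$, and that of $g_x$ starts in degree three. Consequently*

$$
z_t+i\Lambda z=\mathcal N[z]+\mathcal R,\qquad\|\mathcal R\|_{L^1_tH^{N-1}}\lesssim\mathcal D^2. \tag{3.6}
$$

*Here $\mathcal N=\mathcal N_2+\dots+\mathcal N_9$ has purely imaginary symbols in $S(1,0)$ that vanish to order two.*

*Proof.* We have $q_t=w_t+\Pi(hw_t)$ and $\Lambda^2q=w-(w+G)_{xx}$. Moreover $(\sigma(w)-w-G)_x=h(w+G)_x$ and $w+G=q+\Lambda^{-2}G$. Therefore

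$$
w_{tt}=-\Lambda^2q+(hq_x)_x+g_x,
$$

which proves (3.5).

Write $f=\mathcal O_r$ if $\|f\|_{L^\infty}\lesssim\|z\|_{L^\infty}^r$ and $\|f\|_{H^{N+1}}\lesssim\|z\|_{L^\infty}^{r-1}\|z\|_{H^N}$. The standard product and Moser estimates give $\mathcal O_r\mathcal O_{r'}=\mathcal O_{r+r'}$. They also show that a smooth function of $w$ of size $O(w^9)$ is $\mathcal O_9$. The operators $\Pi$ and $\Lambda^{-2}\partial_x$ preserve $\mathcal O_r$.

Iterating $w=q-\Pi G(w)$ therefore expresses $w$, $h$ and $g$, up to $\mathcal O_9$, as polynomial expressions in $q$ of degree at most $8$. Their symbols are bounded with all derivatives. Substitute $q=\Lambda^{-1}\operatorname{Re}z$ and note that $\langle\Xi\rangle\prod\langle\xi_j\rangle^{-1}\in S(0,0)$. This gives the expansions. By (3.4), the remainders are $O(\mathcal E^3\mathcal S^2)$ in $L^1_tH^N$.

Finally, $\Pi=-\partial_x^2\Lambda^{-2}$. So each term on the right of (3.5) contains two derivatives, and its symbol is purely imaginary. ∎

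## 4. Multilinear estimates

Decompose each input of a density $m\in S(a,b)$ using the $\varphi_k$. The tuple $(k_1,\dots,k_d)$ corresponds to the box $|\theta_j-\delta k_j|<\delta$. Relabel so that $|k_1|\ge\dots\ge|k_d|$.

Cut the symbol off smoothly to a slightly larger box. Its kernel is then bounded by a constant times $\langle k_1\rangle^a\langle k_3\rangle^b\prod W(y_j)$. Hence

$$
|m[z_{k_1},\dots,z_{k_d}]|\lesssim\langle k_1\rangle^a\langle k_3\rangle^b\prod_jA_{k_j}. \tag{4.1}
$$

Only tuples with $\sum\iota_jk_j=O(1)$ occur. Thus $\langle k_1\rangle\approx\langle k_2\rangle$. Once $k_3,\dots,k_d$ are fixed, each of $k_1,k_2$ determines the other up to $O(1)$.

The same argument applies to general inputs $f_j$. Put the two highest inputs in $L^2$ and the others in $L^\infty$, and use Cauchy–Schwarz in $k_1$. This gives the fixed-time bound

$$
\|m[f_1,\dots,f_d]\|_{L^1_x}\lesssim\prod_j\|f_j\|_{H^{s_j}}\quad\text{if } s_j\ge b+2\text{ and }s_i+s_j\ge a\ \ (i\ne j). \tag{4.2}
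$$

We need two algebraic facts about low frequencies.

First, suppose that a density $m$ vanishes to order $e+2\ge2$. With $\mathbf e_r$ the coordinate vectors, set

$$
j_m=\sum_r\frac{m(\xi_r\mathbf e_r)}{i\xi_r}\prod_{r'\ne r}\chi(\xi_{r'}). \tag{4.3}
$$

Then $j_m\in C_c^\infty$ vanishes to order $e+1$, and $m-i\Xi j_m$ vanishes on all coordinate axes.

Second, a smooth symbol vanishing on all coordinate axes can be written as

$$
m=\sum_{i<j}\xi_i\xi_jm_{ij}, \tag{4.4}
$$

with derivatives of $m_{ij}$ controlled on bounded sets. To see this, let $T_i$ be the operation of setting $\xi_i=0$, and expand $m=\prod_i(T_i+(1-T_i))m$. The terms with at most one factor $1-T_i$ are zero.

Call a tuple *unbalanced* if $|k_2|\ge L\langle k_3\rangle$.

**Lemma 4.1.** *Let $m\in S(2N,b)$ be a density of degree $d$. Each input may be translated arbitrarily.*

*(i) Let $d=4$ and $b\le4$. If $m$ vanishes on the boxes of all tuples that are not unbalanced, then $\|m[z]\|_{L^1_{t,x}}\lesssim\mathcal D^2$.*

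*(ii) Let $d\ge5$ and $b\le36$, and let $m$ vanish on the coordinate axes. If $d=5$, assume also that $m=0$ where $\max|\theta_i-\theta_j|\le6\delta$. Then $\|m[z]\|_{L^1_{t,x}}\lesssim\mathcal E\mathcal D^2+\mathcal D\mathcal S$.*

*(iii) Let $d\ge7$ and $b\le N-6$, and let $m$ vanish on the coordinate axes. Then $\|m[z]\|_{L^1_{t,x}}\lesssim\mathcal E\mathcal D^2$.*

*(iv) Let $d=6$ and $b\le N-6$, with three signs of each kind. If $m$ vanishes to order two and vanishes on the diagonal, then $|\iint m[z]\,dx\,dt|\lesssim\mathcal E\mathcal D^2$.*

*For $d\ge6$, the bounds in (ii) and (iii) hold for $|\iint m[z]\,dx\,dt|$ if vanishing on the axes is replaced by vanishing to order two.*

*Proof.* The last statement follows from (4.3). For the rest, we split the tuples into three classes.

**Unbalanced tuples.** Put $A_{k_1}A_{k_{d-1}}$ and $A_{k_2}A_{k_d}$ in $L^2_{t,x}$, and the other factors in $L^\infty$. Cauchy–Schwarz in $k_1$ bounds the total by

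$$
\mathcal B_2^2\,\mathcal E^{d-4}\sum_{k_3,\dots,k_d}\langle k_3\rangle^b\langle k_{d-1}\rangle^{-6}\langle k_d\rangle^{-6}\prod_{j=3}^{d-2}\langle k_j\rangle^{-N}.
$$

The sum converges if $d=4$ and $b\le4$, or if $d\ge5$ and $b\le N-2$. This proves (i) and handles these tuples in (ii)–(iv).

**Other tuples with $|k_3|\ge20$.** Here $|k_1|\approx|k_3|=:M$, and the weight in (4.1) is $M^{2N+b}$. Call an index *large* if its modulus exceeds $M/2$. An index that is not large is far from $k_1$ and $k_2$.

We partition the indices into two groups and some singletons. Each group is a far pair or a close triple of large indices, and is estimated in $L^2$ by (3.2) or (3.3). Singletons are estimated by (3.1).

- If $k_{d-1}$ is not large, take the pairs $(k_1,k_{d-1})$ and $(k_2,k_d)$. Then $k_3$ is a large singleton.
- If $k_{d-1}$ is large and a far pair exists, remove one, choosing $(k_1,k_d)$ if $k_d$ is not large. The remaining indices are large. They contain a far pair or are close, which supplies the second group.
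- If no far pair exists, all indices are large and close. For $d=5$ the term is zero by assumption. For $d\ge6$, take two triples.

After summing over its other indices, each part gains at least $\langle k\rangle^{-N}$, where $k$ is its largest index. A triple gains $\langle k\rangle^{-N-40}$. We reserve $\langle k\rangle^{-2}$ to sum in $k$.

If three parts contain a large index, they absorb $M^{3N-6}$. This gives the bound $\mathcal E\mathcal D^2$ for $b\le N-6$. There are only two other cases: $d=5$ with a pair and a triple, and $d=6$ with all indices close. In these cases the two groups absorb $M^{2N+36}$, which gives $\mathcal D\mathcal S$. This suffices for (ii) and (iii).

In (iv) it remains to treat close tuples. The differences $\theta_i-\theta_j$ with $\iota_i=-\iota_j$ span the linear functions vanishing on the diagonal. Near the box, Taylor's formula therefore gives

$$
m=\sum_{\iota_i=-\iota_j}(\theta_i-\theta_j)m_{ij},\qquad|\partial^\gamma m_{ij}|\lesssim M^{2N+b}.
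$$

The factor $\theta_i-\theta_j$ differentiates the product of inputs $i$ and $j$. Represent each term by its kernel and bound that differentiated product by $\mathcal B_1$. The other four inputs form a triple and a singleton. There are now three parts with large indices, so the bound is $\mathcal E\mathcal D^2$.

**The remaining tuples.** There are finitely many, so weights play no role. By (3.1)–(3.3), any product $A_{k_i}A_{k_j}A'_{k_r}$ has $L^2$ norm $O(\mathcal S+\mathcal E\mathcal B)$, whether or not its indices are close.

In (ii) and (iii), formula (4.4) replaces two factors $A$ in (4.1) by $A'$. For $d\ge6$, form two triples with one primed factor each. This gives $\mathcal E^{d-6}(\mathcal S+\mathcal E\mathcal B)^2$.

For $d=5$, the support assumption gives $\max k_j-\min k_j\ge5$. Take an unprimed factor. Its index is far from the maximum or from the minimum. Removing this far pair leaves a triple with a primed factor. This gives $\mathcal B(\mathcal S+\mathcal E\mathcal B)$.

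In (iv), only the restriction of $m$ to $\Xi=0$ matters. By Taylor's formula, this restriction is a combination, with smooth coefficients, of quadratic forms vanishing on the diagonal.

On $\Xi=0$, every quadratic form is a combination of the monomials $\theta_i\theta_r$ with $i\ne r$. It vanishes on the diagonal exactly when the coefficients sum to zero. Any two such monomials are joined by a chain of moves, each replacing one input by an input of the opposite sign. Hence, on $\Xi=0$,

$$
m=\sum_{\iota_i=-\iota_j,\ r\notin\{i,j\}}(\theta_i-\theta_j)\,\theta_r\,m_{ijr}.
$$

Each term contains a differentiated pair, a triple with a primed factor, and a singleton. The pair is bounded by $\mathcal B_1$ or $\mathcal B_2$. The total is $O(\mathcal B(\mathcal S+\mathcal E\mathcal B)\mathcal E)$. ∎

## 5. Almost conserved densities

Call a pair $(\rho,j)$ of finite sums of densities *almost conserved* if

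$$
\|\rho[z]\|_{L^\infty_tL^1_x}\lesssim\mathcal E^2,\qquad\|\partial_t\rho[z]+\partial_xj[z]\|_{L^1_{t,x}}\lesssim\mathcal D^2 .
$$

In each case below, the first bound follows from (4.2).

### 5.1. Corrections of degree at least four

**Proposition 5.1.** *Let $1\le a\le2N$, $b\le4$ and $e\in\{0,1\}$. Suppose that*

$$
\partial_t\rho[z]+\partial_xj[z]=s[z]+O_{L^1_{t,x}}(\mathcal D^2),
$$

*where $s\in S(a,b)$ is a finite sum of densities of degree at least four that vanish to order $e+2$. Suppose that $s_4$ is skew.*

*Then there are $\rho',j'\in S(a,b+4)$, of degree at least four and vanishing to orders $e$ and $e+1$, such that*

$$
\|\partial_t(\rho+\rho')[z]+\partial_x(j+j')[z]\|_{L^1_{t,x}}\lesssim\mathcal D^2.
$$

*The quartic parts $\rho_4',j_4'$ contain only the sign patterns of $s_4$. Near the diagonal they satisfy (2.2) with $s=s_4$.*

*Proof.* *Degree four.* Choose a real symmetric cutoff, even in each variable, with bounded derivatives and balanced support. Require it to equal $1$ where $M_1\le L'M_3$, with $L'$ large. Such a cutoff is obtained by mollifying an indicator function.

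Split $s_4$ with this cutoff. Lemma 4.1(i) bounds the outer part. Lemma 2.2 cancels the balanced part with $\rho_4'\in S(a-1,b+4)$ and $j_4'\in S(a,b+4)$. Substituting $\mathcal N$ into $\rho_4'$ produces densities of degree at least five in $S(a,b+4)$ that vanish to order $e+2$. Substituting $\mathcal R$ gives $O_{L^1}(\mathcal D^2)$, by (4.2).

*Degree five.* Modify the flux by (4.3), so that the current quintic source $s_5$ vanishes on the axes. Let $\chi_5$ be a smooth function of the differences $\theta_i-\theta_j$. Choose it equal to $1$ when all have modulus at most $6\delta$, and equal to $0$ when one has modulus at least $12\delta$.

The sum of five signs is odd. So on the support of $\chi_5$,

$$
|\Omega|\ge\langle\theta_1\rangle-48\delta\gtrsim M_1.
$$

Thus $\rho_5'=\chi_5s_5/(i\Omega)$ lies in $S(a-1,b+4)$ and cancels $\chi_5s_5$. Its nonlinear time derivative is treated as before. Lemma 4.1(ii) bounds $(1-\chi_5)s_5$.

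*Higher degrees.* Modify the flux by (4.3) and apply Lemma 4.1(ii). ∎

### 5.2. Densities without loss of derivatives

For a complex function $F$, set

$$
\mathsf e[F]=\tfrac12\big(|F|^2+|V(D)F|^2+|\Lambda^{-1}F|^2\big),\qquad\mathsf j[F]=\operatorname{Re}\big(F\,\overline{V(D)F}\big).
$$

These are the Klein–Gordon energy density and flux of $\Lambda^{-1}F$. They satisfy $\partial_t\mathsf e+\partial_x\mathsf j=0$ when $F_t=-i\Lambda F$. Also $\int\mathsf e[F]\,dx=\|F\|_{L^2}^2$, and

$$
(\mathsf e\mp\mathsf j)[F]=\tfrac12|(1\mp V(D))F|^2+\tfrac12|\Lambda^{-1}F|^2. \tag{5.1}
$$

Fix an even Schwartz function $K\ge0$ with $\int K=1$ and $\operatorname{supp}\hat K\subset[-1,1]$.

**Proposition 5.2.** *Let $f$ be real with $|f^{(r)}(\theta)|\lesssim_r\langle\theta\rangle^{N-r}$, and put $F=f(D)z$. There is an almost conserved pair $(\rho,j)$ in $S(2N,8)$ with quadratic part*

$$
\rho_2[z]=K*\mathsf e[F],\qquad j_2[z]=K*\mathsf j[F].
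$$

*If $f=0$ on $(-\lambda,\lambda)$ with $\lambda\ge10$, then $\rho$ and $j$ vanish to orders one and two. In that case their cubic parts are supported where $|\Xi|\le1$ and $\max|\xi_i|\ge\lambda-1$.*

*Proof.* **Step 1: a commutator bound.** Let $m\in S(2N,b)$ be a density of degree two or three. Call it *regular* if the following holds wherever $M_1\gg M_3$ and $\xi_i,\xi_j$ are the two largest frequencies:

- if $\iota_i=\iota_j$, then $m$ obeys the $S(2N-1,b)$ bounds;
- if $\iota_i=-\iota_j$, then $(\partial_{\xi_i}-\partial_{\xi_j})m$ obeys those bounds.

Substitute $\mathcal T(h,z)$, or its conjugate, into each input of $m$ in turn, and add the results. Denote the sum by $m_{\mathcal T}$, regarded as a density with inputs $(\Lambda h,z,\dots,z)$. We claim that

$$
m\text{ regular}\quad\Longrightarrow\quad m_{\mathcal T}\in S(2N,b+1). \tag{5.2}
$$

Let the replaced input have sign $\iota$. Let the new $z$ input have sign $\iota'$ and frequency $\xi$, and let $h$ have frequency $\eta$. The substitution contributes the factor $\mathsf t/\langle\eta\rangle$, where

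$$
\mathsf t=-\tfrac{i\iota}2(\xi+\eta)\big(V(\xi)+\iota\iota'V(\xi+\eta)\big).
$$

This factor and its derivatives are $O(M_3)$ in three cases: in the balanced region, when $\eta$ is one of the two largest frequencies, and when $\xi$ is not one of them.

It remains to treat substitution into the two largest $z$ inputs, say $\xi_1$ and $\xi_2$, when $M_1\gg M_3\ge\langle\eta\rangle$. Write $V=\operatorname{sgn}+V_1$, where $V_1$ is a symbol of order $-2$ at infinity. Then

$$
\mathsf t=-i\iota\,\mathbf 1_{\iota=\iota'}\big(|\xi|+\eta\operatorname{sgn}\xi\big)-\tfrac{i\iota}2(\xi+\eta)\big(V_1(\xi)+\iota\iota'V_1(\xi+\eta)\big).
$$

Only the term $|\xi|$ is not $O(M_3)$. Up to the factor $\langle\eta\rangle^{-1}$, it contributes

$$
-i\iota_1|\xi_1|\,m(\xi_1+\eta,\xi_2,\dots)-i\iota_2|\xi_2|\,m(\xi_1,\xi_2+\eta,\dots).
$$

If $\iota_1=\iota_2$, regularity bounds each term. Otherwise the sum equals $-i\iota_1$ times

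$$
(|\xi_1|-|\xi_2|)\,m(\xi_1,\xi_2+\eta,\dots)+|\xi_1|\,\eta\int_0^1(\partial_1-\partial_2)m\big(\xi_1+\tau\eta,\xi_2+(1-\tau)\eta,\dots\big)\,d\tau .
$$

Since $|\xi_1|-|\xi_2|=\pm(\xi_1+\xi_2)=O(M_3)$, this proves (5.2).

**Step 2: the cubic correction.** The symbol $\rho_2$ is a sum of terms $\hat K(\Xi)f_1(\xi_1)f_1(-\xi_2)$, where $f_1$ satisfies the same bounds as $f$. So $\rho_2$ is regular with $b=0$.

The cubic part $s_3$ of $\partial_t\rho_2+\partial_xj_2$ is $(\rho_2)_{\mathcal T}$ with $\Lambda h$ replaced by $\alpha\operatorname{Re}z$. It is skew and lies in $S(2N,1)$.

Suppose that $M_1\gg M_3$ and that $\xi_i,\xi_j$ are the largest frequencies of $s_3$. Put $\partial_*=\partial_{\xi_i}-\partial_{\xi_j}$. Step 1 writes $s_3$ as sums and integrals of products, each obeying the $S(2N,1)$ bounds. Every factor in these products is either annihilated by $\partial_*$ or is a classical one-variable symbol evaluated at a frequency of size $M_1$. Therefore $\partial_*s_3$ obeys the $S(2N-1,1)$ bounds in this region.

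Define $\rho_3,j_3$ by (2.1). Lemma 2.1 gives $\rho_3\in S(2N,2)$. In the same region there are two cases.

- If $\iota_i=\iota_j$, then $|\Omega|\approx M_1$. So $\rho_3$ obeys the $S(2N-1,1)$ bounds.
- If $\iota_i=-\iota_j$, then $\Omega=O(M_3)$ and $\partial_*\Omega=\pm(V(\xi_i)+V(\xi_j))=O(M_1^{-2})$, with all derivatives. The operator $\partial_*$ annihilates $\Xi$ and commutes with composition by $\pi$. So $\partial_*\rho_3$ obeys the $S(2N-1,3)$ bounds.

Thus $\rho_3$ is regular with $b=3$. By (R3), $j_3\in S(2N,3)$.

**Step 3: completion.** By (5.2), Lemma 3.1, (R2) and (4.2),

$$
\partial_t(\rho_2+\rho_3)[z]+\partial_x(j_2+j_3)[z]=s[z]+O_{L^1}(\mathcal D^2),
$$

where $s\in S(2N,4)$ has degree at least four.

These sources arise by substituting $\mathcal N$ into real-valued densities with real symbols. Hence they are skew and vanish to order two. If $f=0$ near the origin, then they and $s_3$ vanish to order three. Apply Proposition 5.1 with $e=0$ or $e=1$, respectively.

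The support statement follows from (2.1), because each term of $s_3$ retains one input of $\rho_2$. ∎

### 5.3. The defocusing coefficient

We now allow a loss of derivatives. By Lemma 2.1(a), applied with one extra frequency $-\Xi$,

$$
U_2=\frac{i\mathcal N_2}{\langle\Xi\rangle-\Omega}\in S(2,0).
$$

The equation for $z+U_2[z]$ has no quadratic terms. Its cubic terms have imaginary symbols in $S(3,0)$. The same division gives $U_3\in S(4,0)$ that removes all cubic terms except those with two plus signs and one minus sign.

Thus $\zeta=z+U_2[z]+U_3[z]$ satisfies

$$
\zeta_t+i\Lambda\zeta=-iC[z]+\mathcal N'[z]+(\text{terms linear in }\mathcal R). \tag{5.3}
$$

Here $C(\theta_1,\theta_2,\theta_3)\in S(3,0)$ is real and has signs $(+,-,+)$. The sum $\mathcal N'\in S(5,0)$ has degree at least four. Both vanish to order two.

**Lemma 5.3.** *The diagonal value of $C$ is*

$$
\kappa(\theta):=C(\theta,\theta,\theta)=\frac{\theta^2(8\alpha^2\theta^2+9\beta)}{24\langle\theta\rangle^3}.
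$$

*Proof.* By continuity we may take $\theta\ne0$. Put $\phi=\theta x-\nu t$ and

$$
w=\tau\cos\phi+c_2\tau^2\cos2\phi+c_3\tau^3\cos3\phi,\qquad\nu=\langle\theta\rangle+\nu_2\tau^2 .
$$

At $\tau=0$, the operator $\partial_t^2-\partial_x^2+1$ multiplies the second and third harmonics by $-3$ and $-8$. So $w$ solves (1.3) modulo $O(\tau^4)$, for a suitable $c_3$, provided that

$$
c_2=\tfrac23\alpha\theta^2,\qquad2\langle\theta\rangle\nu_2=\theta^2\big(\alpha c_2+\tfrac34\beta\big).
$$

The derivation of (5.3) uses only Taylor expansion, products and Fourier multipliers. It therefore applies to this trigonometric polynomial, modulo $O(\tau^4)$.

Both $z$ and $\zeta$ are functions of $\phi$ equal to $\tau\langle\theta\rangle e^{i\phi}+O(\tau^2)$. The coefficient of $\tau^3e^{i\phi}$ in (5.3) gives $\nu_2\langle\theta\rangle=\kappa(\theta)\langle\theta\rangle^3$. ∎

Since $\beta>0$, we can write

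$$
\tfrac12\kappa(\theta)=\theta^2\kappa_0(\theta)^2,\qquad\langle\theta\rangle^{-3/2}\lesssim\kappa_0\lesssim1,\qquad|\kappa_0^{(r)}|\lesssim_r\kappa_0. \tag{5.4}
$$

### 5.4. Frequency-localized densities

Put $\bar V(\theta_1,\theta_2)=(\omega(\theta_1)-\omega(\theta_2))/(\theta_1-\theta_2)$. This function is bounded with all derivatives and vanishes at the origin.

**Proposition 5.4.** *Let $0\le a\le2N-9$. Let $\mu(\theta_1,\theta_2)$ be a real symmetric symbol with signs $(+,-)$, supported in $|\theta_i-\delta k|\le4\delta$. Assume that all its derivatives are $O(\langle k\rangle^a)$ and that it vanishes to order $e\in\{0,1\}$. Then there is an almost conserved pair*

$$
\rho[z]=\mu[\zeta]+\rho'[z],\qquad j[z]=(\bar V\mu)[\zeta]+j'[z],
$$

*where $\rho',j'$ have degree at least four. Expanded in $z$, all terms lie in $S(a+13,0)$. Those of $\rho$ vanish to order $e$, and those of $j$ to order $e+1$.*

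*The quartic corrections have signs $(+,-,+,-)$. On the diagonal,*

$$
j_4'-V(\theta)\rho_4'=\tfrac12\kappa(\theta)\frac{d}{d\theta}\mu(\theta,\theta)+\tfrac12\kappa_1(\theta)\mu(\theta,\theta), \tag{5.5}
$$

*where $\kappa_1$ does not depend on $\mu$.*

*Proof.* Expanded in $z$, $\mu[\zeta]$ lies in $S(a+8,0)$. By (4.2), the terms containing $\mathcal R$ in its time derivative are $O_{L^1}(\mathcal D^2)$.

By (5.3), the other terms of $\partial_t\mu[\zeta]+\partial_x(\bar V\mu)[\zeta]$ have degree at least four. They lie in $S(a+9,0)$ and vanish to order $e+2$. The quartic term is skew. Before symmetrization, its symbol is

$$
s_4=-i\mu(\theta_1-\theta_2+\theta_3,\theta_4)\,C(\theta_1,\theta_2,\theta_3)+i\mu(\theta_1,\theta_2-\theta_3+\theta_4)\,C(\theta_2,\theta_3,\theta_4).
$$

Proposition 5.1 gives corrections in $S(a+9,4)\subset S(a+13,0)$.

To obtain (5.5), evaluate (2.2) at $\theta_1=\theta_3=\theta+\tau$ and $\theta_2=\theta_4=\theta-\tau$. Symmetrization has no effect at these points. We have $\Xi=4\tau$, $\Omega=4V(\theta)\tau+O(\tau^3)$, and

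$$
s_4=-2i\tau\Big(\kappa\frac{d}{d\theta}\mu(\theta,\theta)+\kappa_1\mu(\theta,\theta)\Big)+O(\tau^2),
$$

where $\kappa_1=\partial_\tau C(\theta+\tau,\theta-\tau,\theta+\tau)|_{\tau=0}$. Compare the coefficients of $\tau$. ∎

## 6. Interaction estimates

Let $(\rho,j)$ and $(\rho_*,j_*)$ be almost conserved. From now on we omit the argument $[z]$. Differentiate

$$
\iint_{x>x'}\rho(t,x)\,\rho_*^y(t,x')\,dx\,dx'
$$

in time and integrate by parts. This gives, uniformly in $y$,

$$
\Big|\iint\big(j\rho_*^y-\rho j_*^y\big)\,dx\,dt\Big|\lesssim\mathcal E^4+\mathcal E^2\mathcal D^2. \tag{6.1}
$$

Write $\mathcal H=\mathcal E^4+\mathcal E\mathcal D^2$.

### 6.1. Comparable frequencies

**Proposition 6.1.** *If $\delta$ is a sufficiently small absolute constant, then*

$$
\mathcal S^2\lesssim\mathcal H,\qquad\mathcal B_1^2\lesssim\mathcal H+\mathcal D\mathcal S.
$$

*Proof.* Apply Proposition 5.4, with $a=N+43$, to the mass and momentum symbols

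$$
\mu_k=\langle k\rangle^{N+42}\psi_k^3(\theta_1)\psi_k^3(\theta_2),\qquad\tilde\mu_k=\tfrac12(\theta_1+\theta_2)\mu_k .
$$

We obtain pairs $(\rho_{(k)},j_{(k)})$ and $(\tilde\rho_{(k)},\tilde j_{(k)})$ in $S(N+56,0)$. Their orders of vanishing are $(0,1)$ and $(1,2)$.

Fix $k\sim l$ and put $\Gamma=(\langle k\rangle\langle l\rangle)^{N+42}$. By (6.1),

$$
J(y):=\iint\Big(\tilde j_{(k)}\rho_{(l)}^y-\tilde\rho_{(k)}j_{(l)}^y+\tilde j_{(l)}^y\rho_{(k)}-\tilde\rho_{(l)}^yj_{(k)}\Big)dx\,dt=O(\mathcal H).
$$

Every product here vanishes to order two. By (R1), it lies in

$$
S(N+56,N+56)\subset S(2N,112),
$$

and $112\le N-6$. We split $J$ into three parts.

**The part quartic in $\zeta$.** Let $J_0$ collect the products of the leading terms in Proposition 5.4. Put $u=\psi_k^3(D)\zeta$ and $u_*=\psi_l^3(D)\zeta$. The inputs of $J_0$ are $(u,\bar u,u_*^y,\overline{u_*^y})$. On $\Xi=0$, its symbol is

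$$
\Gamma\,\frac{\theta_1+\theta_2-\theta_3-\theta_4}2\,\big(\bar V(\theta_1,\theta_2)-\bar V(\theta_3,\theta_4)\big)=\Gamma\,(\theta_1-\theta_4)(\theta_2-\theta_3)\,Q,
$$

with $Q$ as in Lemma 2.1(b).

Let $Q_0\gtrsim\langle k\rangle^{-3}$ be the value of $Q$ at $(\delta k,\delta k,\delta l,\delta l)$. Regard $Q/Q_0-1$ as a function of $(\theta_2,\theta_3,\theta_4)$, and cut it off to a box of side $O(\delta)$ containing the support. After rescaling the box to unit size, this function and all its derivatives are $O(\delta)$, with absolute constants. Its kernel therefore has $L^1$ norm $O(\delta)$. Fix $\delta$ so that this norm is at most $1/2$.

Put $X=\sup_y\|\partial_x(u\overline{u_*^y})\|_{L^2_{t,x}}$. The kernel representation and Cauchy–Schwarz give

$$
\operatorname{Re}J_0(y)\ge\Gamma Q_0\Big(\|\partial_x(u\overline{u_*^y})\|_{L^2_{t,x}}^2-\tfrac12X^2\Big).
$$

**The remaining terms of degree six.** These are products of a quartic correction and a quadratic term in $z$. Consider those whose correction belongs to the index $k$. By (5.5), their total symbol on the diagonal is

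$$
\mu_l(\theta,\theta)\Big[(\tilde j_4'-V\tilde\rho_4')-\theta(j_4'-V\rho_4')\Big]=\tfrac12\Gamma\kappa(\theta)\psi_k^6(\theta)\psi_l^6(\theta).
$$

By (5.4), this is also the diagonal symbol of $\Gamma I(y)$, where

$$
I(y)=\iint|(\psi_k\psi_l)(D)z|^4\,\big|D\,(\kappa_0\psi_k\psi_l)(D)z^y\big|^2\,dx\,dt\ge0.
$$

The symbol of $\Gamma I(y)$ is a density in $S(2N,112)$ that vanishes to order two. By Lemma 4.1(iv), the terms under consideration equal $\Gamma I(y)+O(\mathcal E\mathcal D^2)$. In the same way, those whose correction belongs to $l$ equal $\Gamma I(-y)+O(\mathcal E\mathcal D^2)$.

**All other terms** have degree at least seven. They are $O(\mathcal E\mathcal D^2)$ by Lemma 4.1(iii), in its integrated form.

Altogether,

$$
\Gamma Q_0\Big(\|\partial_x(u\overline{u_*^y})\|_{L^2_{t,x}}^2-\tfrac12X^2\Big)+\Gamma I(y)+\Gamma I(-y)\lesssim\mathcal H.
$$

Dropping the terms $I$ and taking the supremum in $y$ gives $\Gamma Q_0X^2\lesssim\mathcal H$. Inserting this back gives $\Gamma\sup_yI(y)\lesssim\mathcal H$.

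**The bound for $\mathcal S$.** Take $l=k$. By (5.4), $\partial_xZ_k$ is the convolution of $D\kappa_0(D)Z_k$ with a kernel of $L^1$ norm $O(\langle k\rangle^{3/2})$. Hence

$$
\langle k\rangle^{2N+80}\|Z_k^2\partial_xZ_k^y\|_{L^2_{t,x}}^2\lesssim\langle k\rangle^{2N+83}\sup_{y'}I(y')\lesssim\mathcal H .
$$

**The bound for $\mathcal B_1$.** We have $\langle k\rangle^{2N+12}X^2\lesssim\mathcal H$, and must replace $\zeta$ by $z$. The difference

$$
\partial_x(u\overline{u_*^y})-\partial_x\big(\psi_k^3(D)z\;\overline{\psi_l^3(D)z^y}\big)
$$

is a sum of forms of degree at least three that vanish to order one. Their symbols are $O(\langle k\rangle M_1^8)$ with all derivatives, and each has two input frequencies with $\langle\xi_j\rangle\gtrsim\langle k\rangle$.

Multiply the squared $L^2$ norm of this difference by $\langle k\rangle^{2N+12}$. The result is the integral of forms of degree at least six that vanish to order two. After inserting $\chi(\Xi)$, which does not change the integral, they are densities in

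$$
S(16,2N+14)\subset S(2N,30).
$$

Lemma 4.1(ii), in its integrated form, bounds this by $\mathcal E\mathcal D^2+\mathcal D\mathcal S$.

Finally, $z_k=\varphi_k(D)\psi_k^3(D)z$, and our bounds are uniform in translations. Minkowski's inequality gives the bound for $\mathcal B_1$. ∎

### 6.2. High–low interactions

**Proposition 6.2.** *If $R$ is a sufficiently large absolute constant, then $\mathcal B_2^2\lesssim\mathcal H+\mathcal D\mathcal S$.*

*Proof.* Fix $l$ and a sign $\pm$, and put $\lambda=R\langle\delta l\rangle$. Let $\chi_+$ be smooth and real, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. Set

$$
f(\theta)=\langle\theta\rangle^N\chi_+(\pm\theta/\lambda),\qquad F=f(D)z,\qquad
Y=\sup_y\iint(K*|F|^2)\,|z_l^y|^2\,dx\,dt.
$$

Let $(\rho,j)$ be the pair given by Proposition 5.2. Let $(\rho_*,j_*)$ be the pair given by Proposition 5.4, with $a=14$, for

$$
\mu=\tfrac12\langle l\rangle^{12}\big(\langle\theta_1\rangle\langle\theta_2\rangle+\theta_1\theta_2+1\big)\varphi_l(\theta_1)\varphi_l(\theta_2).
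$$

The latter pair lies in $S(27,0)$. Its quadratic part in $z$ is $\langle l\rangle^{12}(\mathsf e,\mathsf j)[\Lambda z_l]$.

Expand (6.1) in $z$. All terms lie in $S(2N,35)$ and vanish to order two.

Each quintic term has one input with $|\theta_i|\ge\lambda-1$ and another with $|\theta_j-\delta l|\le\delta$. It is also supported in $|\Xi|\le2$. It therefore vanishes on the coordinate axes and where $\max|\theta_i-\theta_j|\le6\delta$. By Lemma 4.1(ii), the terms of degree at least five contribute $O(\mathcal E\mathcal D^2+\mathcal D\mathcal S)$.

The quartic term, multiplied by $\pm\langle l\rangle^{-12}$, equals

$$
\iint(K*\mathsf e[F])\,(\mathsf e\mp\mathsf j)[\Lambda z_l^y]\;-\;\iint\big(K*(\mathsf e\mp\mathsf j)[F]\big)\,\mathsf e[\Lambda z_l^y].
$$

By (5.1), the first integral is at least $\frac14\iint(K*|F|^2)|z_l^y|^2$.

On the spectrum of $F$, the operators $1\mp V(D)$ and $\Lambda^{-1}$ agree with convolutions whose kernels have $L^1$ norm $O(1/\lambda)$. To see this, multiply their symbols by $\chi_+(\pm2\theta/\lambda)$ and use $\|\check m\|_{L^1}^2\lesssim\|m\|_{L^2}\|m'\|_{L^2}$. On the spectrum of $z_l$, the operators $\Lambda$ and $D$ agree with convolutions of norm $O(\langle\delta l\rangle)$. All these constants are absolute.

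Hence the second integral is $O(R^{-2})Y$, with an absolute constant. Fix $R$ so that it is at most $Y/8$. Taking the supremum in $y$ gives

$$
\langle l\rangle^{12}Y\lesssim\mathcal H+\mathcal D\mathcal S. \tag{6.2}
$$

For $\pm k\ge L\langle l\rangle$ we have $\langle k\rangle^Nz_k=m_k(D)F$, where $m_k=\langle k\rangle^N\langle\theta\rangle^{-N}\varphi_k$. These are uniformly smooth bumps with bounded overlap, so

$$
\sum_k|m_k(D)F|^2\lesssim W*|F|^2 .
$$

To check this at $x=0$, write $F(x)=(1+ix)\tilde F(x)$ and integrate by parts in frequency. Then use Cauchy–Schwarz on each bump and Plancherel's theorem for $\tilde F$.

Finally, $A_k^2\lesssim W*|z_k|^2$ and $W*W\lesssim W\lesssim W*K$. Therefore

$$
\sum_{\pm k\ge L\langle l\rangle}\langle k\rangle^{2N}\|A_kA_l^y\|_{L^2_{t,x}}^2\lesssim\iint(W*K*|F|^2)\,(W*|z_l^y|^2)\lesssim Y.
$$

Together with (6.2), this proves the proposition. ∎

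## 7. Proof of the theorems

*Proof of Theorem 2.* Propositions 6.1 and 6.2 give $\mathcal D^2\lesssim\mathcal H+\mathcal D\mathcal S$ and $\mathcal S^2\lesssim\mathcal H$. By Young's inequality,

$$
\mathcal D^2\lesssim\mathcal E^4+\mathcal E\mathcal D^2 .
$$

Since $\mathcal D$ is finite, $\mathcal D\lesssim\mathcal E^2$ whenever $\mathcal E$ is below a threshold independent of $T$.

Now apply Proposition 5.2 with $f=\langle\theta\rangle^N$. By (4.2),

$$
\int\rho\,dx=\|z\|_{H^N}^2+O(\mathcal E^3).
$$

Almost conservation then gives

$$
\mathcal E^2\lesssim\varepsilon^2+\mathcal E^3+\mathcal D^2\lesssim\varepsilon^2+\mathcal E^3 .
$$

So, below a fixed threshold for $\mathcal E$, we have $\mathcal E\lesssim\varepsilon$ and $\mathcal D\lesssim\varepsilon^2$, uniformly in $T$.

Equation (1.3) is a symmetrizable hyperbolic system for $(w,w_t,w_x)$. We use the classical local theory [K, M]. Small data in $H^{s+1}\times H^s$, $s\ge2$, give a unique local solution that depends continuously on the data. This solution continues, and keeps any higher Sobolev regularity, as long as its $H^3\times H^2$ norm remains small.

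A continuity argument now gives global existence and the above bounds for $H^\infty$ data. Negative times follow by time reversal.

The space-time estimates follow from (3.4). Here we use $w_t=\operatorname{Im}z$ and $w_x=q_x-\Pi(hw_x)$; the second identity gives $\|w_x\|_{L^6}\lesssim\|z_x\|_{L^6}$.

For general data, approximate by $H^\infty$ data. By continuous dependence, the bounds hold on every compact interval of existence. So the solution is global. ∎

*Proof of Theorem 1.* For a solution of (1.1), put $y=x+E(t,x)$. Then $y_x=n$ and $y_t+vy_x=0$, so $y$ is a Lagrangian mass coordinate. Write the inverse map as $x=y+\eta(t,y)$, and put $w=\eta_y$. Then

$$
E=-\eta,\qquad v=\eta_t,\qquad n=\frac1{1+w}, \tag{7.1}
$$

and the momentum equation becomes

$$
\eta_{tt}+\eta=\sigma(w)_y,\qquad\sigma(w)=P(1)-P\Big(\frac1{1+w}\Big). \tag{7.2}
$$

Differentiating in $y$ gives (1.3). Moreover,

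$$
\sigma'(0)=P'(1),\qquad\sigma'''(0)=P'''(1)+6P''(1)+6P'(1).
$$

After a dilation of $y$, condition (1.2) is exactly the hypothesis of Theorem 2. Since $\partial_x=n\partial_y$, $dx=(1+w)\,dy$ and $v_x=nw_t$, small norms of $(n-1,v_x)$ and $(w,w_t)$ in $H^{N+1}\times H^N$ are equivalent.

Given the initial data, let $w$ be the global solution from Theorem 2. For each $y$, solve the linear ordinary differential equation (7.2) with the initial values prescribed by (7.1). Then $\eta_y-w$ solves $f_{tt}+f=0$ with zero data, so $\eta_y=w$.

Because $w$ is small, $y\mapsto y+\eta(t,y)$ is a diffeomorphism for all $t$. Formula (7.1) therefore defines a global solution of (1.1). Uniqueness and the three estimates transfer through the same change of variables.

The function $t\mapsto\|(w,w_t)(t)\|_{L^\infty}$ lies in $L^8(\mathbb R)$. It is Lipschitz by (1.3) and the uniform Sobolev bound. Hence it tends to zero as $|t|\to\infty$.

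Finally, suppose that $E_0,v_0\in L^2$. Then the energy

$$
\int\Big(\tfrac12\eta_t^2+\tfrac12\eta^2+\int_0^w\sigma(s)\,ds\Big)dy
$$

is finite and conserved, so $\eta$ and $\eta_t$ stay bounded in $L^2$. The inequality $\|f\|_{L^\infty}\lesssim\|f\|_{L^2}^{2/3}\|f_y\|_{L^\infty}^{1/3}$ shows that both tend to zero uniformly. ∎
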